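\documentclass[12pt]{amsart}
\usepackage[text={425pt,650pt},centering]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Hb}{\overline H}
\newcommand{\ep}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\theoremstyle{definition}
\newtheorem{quest}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Analyticity away from flat pieces]{Analyticity away from flat pieces and local rigidity of effective Hamiltonians in two dimensions}
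\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Aubry--Mather theory, complex eikonal equation, effective burning velocity, effective Hamiltonian, Hopf rigidity, inverse problems, stable norm}
\subjclass[2020]{35B27, 35F21, 35R30, 37J51, 53C24}

\begin{abstract}
We study the effective Hamiltonian $\Hb$ of a smooth periodic Hamiltonian in two dimensions which is quadratic in the momentum. Examples are Riemannian metrics, mechanical systems and the combustion model of Majda and Souganidis. We prove that every open arc of a nonminimal level curve of $\Hb$ without flat pieces is real analytic, and that its correctors are smooth, although the medium is only $C^\infty$. Above its minimum, $\Hb$ is real analytic off the closure of its flat pieces, and this region has a Hartogs-type filling property. Two rigidity theorems follow. Strict convexity near any closed curve around the minimum forces the medium to be homogeneous. When there is no drift, isotropy on an arbitrarily short arc forces the associated metric to be flat. We also give a consequence for the effective burning velocity of an arbitrary nonzero flow.
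\end{abstract}

\maketitle

\section{Introduction}

Let $V:\R^2\to\R^2$ be a smooth, $\Z^2$-periodic, divergence free vector field with mean zero. In the model of Majda and Souganidis \cite{MS94}, a thin KPP flame with reaction rate $r>0$ in the flow $V$ has the effective burning velocity
\begin{equation}\label{alpha}
\alpha(p,r)=\inf_{\lambda>0}\frac{r+\Hb(\lambda p)}{\lambda},
\end{equation}
where $\Hb$ is the effective Hamiltonian of $|p|^2+V(x)\cdot p$. Varying $r$ is the same as varying the amplitude of the flow, since the burning velocity of $AV$ at rate $1$ is $A\,\alpha(p,A^{-2})$.

We work with the larger class
\begin{equation}\label{ham}
H(p,x)=\sum_{i,j=1}^2a_{ij}(x)\big(p_i+U_i(x)\big)\big(p_j+U_j(x)\big)+W(x).
\end{equation}
All coefficients are $C^\infty$ and $\Z^2$-periodic, and $(a_{ij})$ is symmetric and positive definite. The flame model is the case $a_{ij}=\delta_{ij}$, $U=V/2$, $W=-|V|^2/4$. By \cite{LPV}, there is exactly one number $\Hb(p)$ for which the cell problem
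\begin{equation}\label{cell}
H(p+Du,x)=\Hb(p)
\end{equation}
has a periodic viscosity solution. The function $\Hb$ is convex. For $E>\min\Hb$, the level set $\Gamma_E=\{\Hb=E\}$ is a closed convex $C^1$ curve. A \emph{flat piece} is a nondegenerate segment in one of these curves, and an open arc of $\Gamma_E$ is \emph{strictly convex} if it contains no flat piece.

\begin{quest}\label{q1}
What is the shape of $\Hb$ away from its flat pieces? How much strict convexity, or how much isotropy, can an inhomogeneous medium have?
\end{quest}

Let us describe what is known. For Riemannian metrics, Bangert \cite{Ba} showed that the absence of a flat piece with a given rational normal forces minimal closed geodesics to foliate the torus. With Hopf's theorem \cite{Ho}, it follows that only flat metrics have an entire strictly convex level curve. Massart and Sorrentino \cite{MaSo} extended the foliation theorem to Tonelli Hamiltonians, and Bialy \cite{Bi} proved the magnetic version of Hopf's theorem. The minimal level, which we do not consider, was recently studied by Yu \cite{Yu}.

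These rigidity theorems need a whole energy level. Jing, Tran and Yu \cite{JTY} pointed out that they do not apply to $\alpha$, because the minimizers in \eqref{alpha} trace a closed curve along which the energy varies. They proved that $\{\alpha(\cdot,1)=1\}$ contains segments when a nonzero flow has sufficiently small or sufficiently large amplitude, and conjectured the same at every amplitude.

Less is known about a single strictly convex arc. The graphs of $p+Du$ over such an arc form a continuous foliation with Lipschitz leaves, a property called $C^0$-integrability. For $C^0$-integrable systems, Arnaud \cite{Ar} proved that a residual set of leaves is $C^1$. In \cite{AABZ} the periodic leaves are shown to be smooth and to be accumulated by KAM tori. Whether $C^0$-integrability implies $C^1$-integrability has been posed as a problem; see \cite{Mo}. Our main result shows that, for \eqref{ham}, much more is true.

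\begin{theo}\label{main1}
Let $E>\min\Hb$, and let $I\subset\Gamma_E$ be a strictly convex open arc. Then $I$ is a real analytic curve with positive curvature. For $p\in I$, problem \eqref{cell} has a unique solution $u_p$ with $u_p(0)=0$. This solution is smooth, and $p\mapsto u_p$ is real analytic from $I$ to $C^k$ for every $k$. The graphs of $p+Du_p$ form a $C^\infty$ foliation of an open subset of $\{H=E\}$.
\end{theo}

\begin{rmk}
By duality, if the stable norm of a smooth Riemannian two-torus is differentiable on an open cone, then it is real analytic there. Theorem \ref{main1} also applies to the burning velocity of the G-equation when $|V|<1$, since $\{p:|p|+V(x)\cdot p\le1\}$ is then an ellipse. Shear flows with nonanalytic profiles show that $u_p$ need not be analytic in $x$.
\end{rmk}

Let $\cO$ be the set of points of $\{\Hb>\min\Hb\}$ which have a neighborhood meeting no flat piece. Equivalently, $\cO$ is the part of $\{\Hb>\min\Hb\}$ on which $\Hb$ is locally strictly convex.

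\begin{theo}\label{main2}
The function $\Hb$ and the map $p\mapsto u_p\in C^k$ are real analytic on $\cO$. Every connected component of $\cO$ meets each level curve in a connected set.
\end{theo}

The second assertion says that strict convexity spreads: if a path in $\cO$ returns to its initial level, then an arc of that level joining its endpoints lies in $\cO$. This gives a Hopf-type theorem in which the energy may vary arbitrarily.

\begin{theo}\label{main3}
Assume that $\cO$ contains a closed curve with nonzero winding number around a minimum point of $\Hb$. Then the metric $(a_{ij})^{-1}$ is flat, $\curl U=0$, and $W$ is constant. In the flame model, $V\equiv0$.
\end{theo}

When there is no drift, the inverse problem for isotropic fronts has a local answer.

\begin{theo}\label{main4}
Let $U=0$ and $E>\min\Hb$. If $\Gamma_E$ contains an arc of an ellipse centered at the origin, then the metric $(E-W)(a_{ij})^{-1}$ is flat. In particular, a smooth Riemannian two-torus whose stable norm agrees with a Euclidean norm on some nonempty open cone is flat.
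\end{theo}

The burning velocity \eqref{alpha} is convex in $p$ and concave in $r$. Theorem \ref{main3} shows that, in every range of amplitudes, one of these two properties fails to be strict.

\begin{cor}\label{flame}
Let $V\not\equiv0$ and $0<r_1<r_2$. Then at least one of the following holds.
\begin{itemize}
\item[(1)] For some $r\in[r_1,r_2]$, the curve $\{\alpha(\cdot,r)=1\}$ contains a segment.
\item[(2)] For some $p\ne0$, the function $\alpha(p,\cdot)$ is affine on $[r_1,r_2]$.
\end{itemize}
\end{cor}

Alternative (2) can occur only where $\Hb$ has a corner, and we do not know how to exclude it. The conjecture of \cite{JTY} at a single prescribed amplitude is not settled here.

The proofs use solutions of \eqref{cell} with complex $p$, for which the equation is elliptic and makes sense with merely smooth coefficients. The planar complex eikonal equation was studied by Magnanini and Talenti \cite{MT}. Our solutions can be viewed as holomorphic tori in a twistor space of the kind used in \cite{LM,BP}. For analytic, nearly integrable twist maps, Mather's $\beta$-function was extended to complex frequencies in \cite{CMSS}. The main new ingredient here is a minimum principle, Proposition \ref{minprin}, which prevents loss of ellipticity near a strictly convex arc. Analyticity then follows by Schwarz reflection.

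\subsection*{Outline of the paper}
Section 2 collects the facts we need from weak KAM theory. In Section 3 we construct the complex solutions and prove Theorem \ref{main1}. The remaining results are proved in Section 4.

\section{Preliminaries}

By uniformization, we may replace $\R^2/\Z^2$ by a torus $\T=\R^2/\Lambda$ on which $a_{ij}=a\,\delta_{ij}$. This changes $\Hb$ only by a linear change of the variable $p$. We write $\av{\cdot}$ for the mean over $\T$, and
\[
p\wedge q=p_1q_2-p_2q_1,\qquad p^\perp=(-p_2,p_1),\qquad e(\psi)=(\cos\psi,\sin\psi).
\]
The dot product is extended bilinearly to $\C^2$. A function $S$ on $\R^2$ has \emph{slope} $p$ if $S-p\cdot x$ is periodic, and its $C^k$ norm is then $|p|+\|S-p\cdot x\|_{C^k}$. If $S,S'$ are Lipschitz with slopes $p,p'$, integration by parts gives
\begin{equation}\label{null}
\av{DS\wedge DS'}=p\wedge p'.
\end{equation}

For $E>\min\Hb$, the function $R=R_E=\sqrt{(E-W)/a}$ is positive, and the cell problem at energy $E$ becomes
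\begin{equation}\label{eik}
X\cdot X=R^2,\qquad X=DS+U.
\end{equation}
A \emph{subsolution} is a real Lipschitz function with a slope such that $|DS+U|\le R$ a.e. One with slope $p$ exists if and only if $\Hb(p)\le E$. Mollifying a subsolution at energy $\min\Hb$, we obtain a smooth $S_*$ with $|DS_*+U|<R$.

A \emph{ray} is an extremal of the action $\int(R|\dot\gamma|-U\cdot\dot\gamma)\,dt$, parametrized by arclength. The increment of a subsolution along any curve is at most its action. We use the following known results.

\begin{itemize}
\item[(P1)] The curve $\Gamma_E$ is $C^1$, and $\partial\Hb(p)$ consists of positive multiples of its outer unit normal $n(p)$. A segment in $\{\Hb>\min\Hb\}$ on which $\Hb$ is affine is a flat piece. See \cite{Ca,EG} and \cite[Theorems 2.1, 2.2]{JTY}.
\item[(P2)] If $S$ is a real $C^1$ solution of \eqref{eik} with a slope, then $DS$ is Lipschitz, locally uniformly in $E$ \cite{Fa}. The integral curves of $X/R$, called \emph{characteristics}, are rays along which the increment of $S$ equals the action. They are therefore minimizing and have no conjugate points.
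\item[(P3)] Let $\cP$ be the set of slopes $p$, with $\Hb(p)>\min\Hb$, of $C^1$ solutions all of whose characteristics are closed in $\T$. If $n(p)$ is parallel to a vector of $\Lambda$ and $p$ lies on no flat piece, then $p\in\cP$. See \cite{Ba,MaSo} and \cite[Theorem 2.3]{JTY}.
\end{itemize}

\begin{lem}\label{direction}
Let $\gamma$ be a characteristic of a $C^1$ solution $S$ with slope $p\in\Gamma_E$. Then $|\gamma(t)|\to\infty$ and $\gamma(t)/|\gamma(t)|\to\pm n(p)$ as $t\to\pm\infty$.
\end{lem}

\begin{proof}
The function $S-S_*$ increases along $\gamma$ at a rate bounded below, so $|\gamma(t)|\to\infty$. If $\Hb(p')\le E$ and $S'$ is a subsolution with slope $p'$, then $S-S'$ is nondecreasing along $\gamma$. Hence $\pm(p'-p)\cdot\gamma(t)$ is bounded above as $t\to\pm\infty$. Every limit point of $\pm\gamma/|\gamma|$ is thus an outer normal at $p$.
\end{proof}

Let $\cR$ be the closure of $\cP$ in $\{\Hb>\min\Hb\}$.

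\begin{lem}\label{real}
The following hold.
\begin{itemize}
\item[(1)] For $p\in\cR$ there is exactly one subsolution $S_p$ at energy $\Hb(p)$ with slope $p$ and $S_p(0)=0$. It is a $C^1$ solution, and $p\mapsto S_p$ is continuous in $C^1$.
\item[(2)] An open arc of $\Gamma_E$ is strictly convex if and only if it lies in $\cR$.
\item[(3)] Write $DS_p+U=Re(\psi_p)$. On a strictly convex open arc, $p\mapsto\psi_p(x)\in\R/2\pi\Z$ is injective for every $x$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Take $p_j\in\cP$ with $p_j\to p$. By (P2), a subsequence of the corresponding solutions converges in $C^1$ to a $C^{1,1}$ solution $S$. Denote their fields by $X_j\to X$.

Let $S'$ be a subsolution with slope $p$. Since $C^{1,1}$ subsolutions are uniformly dense among subsolutions \cite{Be}, it suffices to treat $S'\in C^{1,1}$. The periodic function $f=S-S'$ satisfies $|X-Df|\le|X|$, so $2X\cdot Df\ge|Df|^2$. Sard's theorem holds for $C^{1,1}$ functions on surfaces \cite{Bat}. So if $f$ is not constant, it has a nonempty regular level set, and on it $X_j\cdot Df>0$ for large $j$. An integral curve of $X_j$ which crosses this set never returns, contradicting $p_j\in\cP$. This proves uniqueness. Continuity follows from uniqueness and (P2).

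(2) Points with rational normal are dense in a strictly convex arc, so the arc lies in $\cR$ by (P3). Conversely, suppose that a flat piece $[p,p']$ lies in $\cR$. By (1), the subsolution $(S_p+S_{p'})/2$ is a solution. Strict convexity of discs gives $DS_p=DS_{p'}$, which is absurd.

(3) If $\psi_p(x)=\psi_{p'}(x)$, the two solutions share a characteristic. Lemma \ref{direction} gives $n(p)=n(p')$, and hence $p=p'$.
\end{proof}

\section{The Proof of Theorem \ref{main1}}

\subsection{Complex solutions}
Let $E>\min\Hb$. A \emph{complex solution} at energy $E$ is a smooth solution $S=f+ig$ of \eqref{eik}, with $S(0)=0$ and with a slope $P=p+i\xi$, such that $\Re X\wedge\Im X>0$ everywhere. We call $p$ its \emph{real slope}. Equivalently, $X=Re(\psi)$ with $\psi=\vartheta+ib$ and $b>0$, that is,
\begin{equation}\label{fg}
Df+U=R\cosh b\;e(\vartheta),\qquad Dg=R\sinh b\;e(\vartheta)^\perp .
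\end{equation}

We begin with the linearized equation. Fix a real unit vector $\bn$ and put $\bt=\bn^\perp$. Let $\mathcal H$ be the space of complex functions $\phi$ with slope in $\C\bn$ and $\phi(0)=0$, normed by $\|D\phi\|_{H^3(\T)}$.

\begin{lem}\label{linear}
Let $X$ be a smooth periodic complex vector field with $\Re X\wedge\Im X\ge\ep$, where $0<\ep\le1$. Then $X\cdot D:\mathcal H\to H^3(\T)$ has an inverse of norm at most $C\ep^{-4}$, where $C$ depends only on $\T$ and a bound for $\|X\|_{C^3}$.
\end{lem}

\begin{proof}
Write $X=A+iB$. We have
\[
|X\cdot D\phi|^2=|A\cdot D\phi|^2+|B\cdot D\phi|^2-2(A\wedge B)(D\Re\phi\wedge D\Im\phi).
\]
The first two terms on the right add up to at least $(A\wedge B)^2|D\phi|^2/|X|^2$. Divide by $A\wedge B$ and take the mean. The last term drops out by \eqref{null}, and we get $\|D\phi\|_{L^2}\le C\ep^{-1}\|X\cdot D\phi\|_{L^2}$. Applying this successively to the derivatives of $\phi$, which are periodic, gives the estimate in $H^3$.

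With $z=x_1+ix_2$, the operator $X\cdot D$ is a nonvanishing multiple of $\partial_{\bar z}+\nu\partial_z$ with $|\nu|<1$. The estimate applies to $\partial_{\bar z}+t\nu\partial_z$ for $0\le t\le1$, and $\partial_{\bar z}:\mathcal H\to H^3$ is invertible by Fourier series. The method of continuity gives surjectivity.
\end{proof}

Put $\Phi(s)=s(\sqrt{1+s^2}-1)$, which is convex and increasing on $[0,\infty)$. For a complex solution, let $m(S)=\av{\sinh b}$. Constants below are locally uniform in $E$.

\begin{lem}\label{complex}
Complex solutions have the following properties.
\begin{itemize}
\item[(1)] If $\Hb(p')\le E$, then $(p-p')\wedge\xi\ge c\,\Phi(m(S))>0$. In particular $\Hb(p)>E$.
\item[(2)] At a given energy, $S$ is determined by $p$. It is also determined by $P\cdot\bt$.
\item[(3)] Let $S_j$ have energies $E_j\to E>\min\Hb$ and real slopes $p_j\to p$. Then a subsequence converges locally uniformly. If $\inf_j\min b_j>0$, it converges smoothly to a complex solution. If $\Hb(p)>E$, then $\liminf m(S_j)>0$. If $\Hb(p)=E$, then $m(S_j)\to0$ and the limit is a subsolution.
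\item[(4)] A complex solution $S_0$, with energy $E_0$ and slope $P_0$, belongs to a family $S(\tau,E)$ of solutions of \eqref{eik} with $P\cdot\bt=\tau$. The family is holomorphic and bounded in every $C^k$ on a fixed neighborhood of $(P_0\cdot\bt,E_0)$ in $\C^2$. At each real energy, the real slopes of complex solutions form an open set.
\end{itemize}
\end{lem}

\begin{proof}
(1) Let $S'$ be a subsolution with slope $p'$. By \eqref{null} and \eqref{fg},
\begin{equation}\label{key}
(p-p')\wedge\xi=\big\langle R\sinh b\,\big(R\cosh b-(DS'+U)\cdot e(\vartheta)\big)\big\rangle\ge\av{R^2\Phi(\sinh b)}.
\end{equation}
Now apply Jensen's inequality.

(2) We have $Dg=M(Df+U)^\perp$, where $M(Y)=\sqrt{|Y|^2-R^2}\,Y/|Y|$ is strictly monotone on $\{|Y|>R\}$. By \eqref{null}, two distinct complex solutions therefore satisfy $(p-p')\wedge(\xi-\xi')>0$. Both assertions follow.

(3) Let $d=\operatorname{dist}(p,\Gamma_E)$ and $m=m(S)$. Since $|\xi|\le Cm$, \eqref{key} gives $\Phi(m)\le\av{\Phi(\sinh b)}\le Cdm$. Hence
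\begin{equation}\label{size}
\sqrt{1+m^2}-1\le Cd,\qquad \av{\sinh^2b}\le(Cd+1)m.
\end{equation}
So $DS_j$ is bounded in $L^2(\T)$. By \eqref{fg}, the functions $g_j$ and $f_j-S_*$ have no critical points, and thus their oscillation on a disc equals their oscillation on its boundary. The Courant--Lebesgue lemma now gives equicontinuity.

If $m(S_j)\to0$ along a subsequence, then $Dg_j\to0$ and $|Df_j+U|\to R$ in $L^1$. The limit is then a subsolution, and $\Hb(p)\le E$. If $\Hb(p)=E$, then $m(S_j)\to0$ by \eqref{size}.

For smooth convergence, take the curl of $X=Re(\psi)$ to obtain
\[
R\,e(\psi)\cdot D\psi=\curl U-DR\wedge e(\psi).
\]
In terms of $\zeta=e^{i\psi}$, this reads
\begin{equation}\label{beltrami}
(\partial_{\bar z}+\zeta^2\partial_z)\zeta^{\pm1}=\pm Q(x,\zeta)\zeta^{\pm1},
\end{equation}
where $Q$ is a quadratic polynomial in $\zeta$ with smooth coefficients. If $b\ge\delta>0$, then $|\zeta|\le e^{-\delta}$. The $L^q$ theory of the Beltrami equation \cite{AIM} bounds $D\zeta$ in $L^q$ for some $q>2$, and Schauder estimates then bound $\zeta$ in every $C^k$. The function $\zeta^{-1}$ is bounded in $L^2$ by \eqref{size}, and hence in every $C^k$ by \eqref{beltrami}.

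(4) Apply the holomorphic implicit function theorem to $S=S_0+(\tau-P_0\cdot\bt)\,\bt\cdot x+\phi$ with $\phi\in\mathcal H$, using Lemma \ref{linear}. The $C^k$ bounds follow from \eqref{beltrami}, which also holds for complex $E$ near $E_0$. For real $E$ the members of the family are complex solutions, and $\tau\mapsto p$ is injective by (2). It is open by invariance of domain.
\end{proof}

\begin{lem}\label{start}
If $p_0\in\cP$, there are complex solutions at energy $\Hb(p_0)$ whose real slopes tend to $p_0$.
\end{lem}

\begin{proof}
Let $S_0=S_{p_0}$ and $X_0=DS_0+U$. By Lemma \ref{direction}, the characteristics are simple closed curves in one primitive class $k\in\Lambda$. The characteristic through $x$ joins $x$ to $x+k$, and these points are not conjugate. Its initial angle and its length are continuous in $x$, so they are smooth by the implicit function theorem (compare \cite{AABZ}). Thus $S_0$ is smooth, and the characteristics are the fibers of a smooth submersion $y:\T\to\R/\Z$. We arrange that $X_0\wedge Dy>0$.

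Let $[h](y)$ be the integral of $h$ over one period of the flow of $X_0$. The equation $X_0\cdot D\phi=h$ has a smooth solution with a slope whenever $[h]$ is constant. We look for a formal solution $\sum s^jS_j$ of \eqref{eik} with real $S_j$, which requires
\[
2X_0\cdot DS_j=-\sum_{l=1}^{j-1}DS_l\cdot DS_{j-l}\qquad(j\ge1).
\]
Take $DS_1=[|Dy|^2]^{-1/2}Dy$. Then $[|DS_1|^2]=1$, and the equation for $S_2$ is solvable. For $j\ge2$ we may add $c_j(y)Dy$ to $DS_j$. This changes the bracket of the right side of the next equation by $-2c_j[|Dy|^2]^{1/2}$, so we can choose $c_j$ to make that bracket vanish.

Now set $\tilde S=\sum_{j\le9}(i\ep)^jS_j$ and $\tilde X=D\tilde S+U$. Then $\Re\tilde X\wedge\Im\tilde X\ge c\ep$, and $\tilde X\cdot\tilde X-R^2=O(\ep^{10})$ in $H^3$. By Lemma \ref{linear}, for small $\ep>0$ the equation
\[
2\tilde X\cdot D\phi=R^2-\tilde X\cdot\tilde X-D\phi\cdot D\phi
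\]
is solved by contraction in the ball of radius $\ep^5$ in $\mathcal H$. The function $\tilde S+\phi$ is smooth by \eqref{beltrami}. Up to an additive constant, it is the required complex solution.
\end{proof}

\subsection{A minimum principle}
Complex solutions can degenerate only if $\min b\to0$. The next result describes what must then happen along the limiting ray.

\begin{prop}\label{minprin}
Let $S_j$ be complex solutions at energies $E_j\to E>\min\Hb$ which converge locally uniformly to $S_\infty$. Suppose that $b_j$ attains its minimum $\delta_j$ at $x_j$, and that
\[
\delta_j\to0,\qquad x_j\to x_0,\qquad \vartheta_j(x_j)\to\vartheta_0.
\]
Let $\gamma$ be the ray at energy $E$ with $\gamma(0)=x_0$ and $\dot\gamma(0)=e(\vartheta_0)$, and put
\[
\sigma(t)=S_\infty(\gamma(t))-S_\infty(x_0)-\int_0^t\big(R(\gamma)-U(\gamma)\cdot\dot\gamma\big)\,dt' .
\]
If $\gamma|_{[-T,T]}$ contains no pair of conjugate points, then there is no $\kappa\in\C$ for which both $\Re(\kappa\sigma(T)^2)$ and $\Re(\kappa\sigma(-T)^2)$ are positive.
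\end{prop}

\begin{proof}
Suppose that such a $\kappa$ exists. We will choose a large $M$, then a small $r$, and finally let $j\to\infty$. The constants $c,C$ do not depend on these choices, and we mostly omit the index $j$.

\medskip
{\bf Step 1: Coordinates.} Write $\dot\gamma=e(\theta(t))$ and pull everything back by the immersion
\[
x=\gamma(t)+y\,\dot\gamma(t)^\perp,\qquad |t|\le T,\quad |y|\le r.
\]
The action of a graph $y(t)$ at energy $E_j$ has the Lagrangian
\[
L(t,y,v)=R\sqrt{(1-\dot\theta y)^2+v^2}-U\cdot(x_t+vx_y).
\]
Write its Euler--Lagrange equation as $\ddot y=B(t,y,\dot y)$. The functions $L$ and $B$ are smooth, holomorphic in $v$ near $0$, and real for real $v$. They converge smoothly to their counterparts $L^\infty,B^\infty$ at energy $E$, and $B^\infty(t,0,0)=0$.

Where $|\psi-\theta|\le1$ modulo $2\pi$, define
\[
v(t,y)=(1-\dot\theta y)\tan(\psi-\theta),\qquad \rho=\Im v .
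\]
Let $\Omega_j$ be the compact set of those points at which $|v|\le r$. On this set $b/2\le\rho\le2b$. The relation $DS+U=Re(\psi)$ says that
\[
S_y=L_v(t,y,v),\qquad S_t+vS_y=L(t,y,v).
\]
Put $Z=\partial_t+v\partial_y$. Differentiating the second identity in $y$ gives $Z(L_v)=L_y$. Therefore
\begin{equation}\label{burgers}
ZS=L(t,y,v),\qquad Zv=B(t,y,v).
\end{equation}

\medskip
{\bf Step 2: An elliptic operator.} We have $\bar Z=Z-2i\rho\,\partial_y$. Set
\[
\cD=(\bar Z-\mu)Z,\qquad \mu=\frac{\Im(\bar Zv)}{\rho}=\frac{\Im B}{\rho}-2\Re v_y .
\]
The choice of $\mu$ makes all coefficients of $\cD$ real. Its principal symbol is $(\eta_1+\eta_2\Re v)^2+\rho^2\eta_2^2$, and it has no term of order zero. With $N=1+|v_y|$, we have $|\mu|\le CN$.

Let $w$ be a function on $\Omega_j$ with $Zw=G(t,y,v)$. Assume that $G$ is holomorphic in $v$, real for real $v$, and converges smoothly as $j\to\infty$ to a function vanishing to second order at $y=v=0$. Then $G'=G_t+vG_y+BG_v$ has the same properties. For large $j$, the functions $G,G'$ are $O(r^2)$, their derivatives in $y$ and $v$ are $O(r)$, and their imaginary parts are $O(r\rho)$. By \eqref{burgers},
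\[
\cD w=G'-2i\rho\,(G_y+G_vv_y)-\mu G .
\]
Also $\cD(w^2)=2w\,\cD w+2G\,(G-2i\rho w_y)$. Since $\rho\le r$, we obtain
\begin{equation}\label{errors}
|\cD\Im w|\le Cr\rho N,\qquad |\cD(w^2)|\le Cr^2|w|N+Cr^3(1+|w_y|).
\end{equation}

\medskip
{\bf Step 3: Three such functions.} As there are no conjugate points, the Jacobi equation along $\gamma$ has two independent solutions $J_1,J_2$ which are positive on $[-T,T]$. Let $\omega(t)>0$ be the factor which makes Wronskians constant, and define
\begin{gather*}
F_l=\omega\,(J_lv-\dot J_ly)\qquad(l=1,2),\\
\Sigma=S-S_\infty(x_0)-\int_0^tL^\infty(t',0,0)\,dt'-yL_v^\infty(t,0,0).
\end{gather*}
Step 2 applies to $F_l$, because $F_l$ is a first integral of the linearized equation. It applies to $\Sigma$, because $Z\Sigma$ is $L$ minus the first order Taylor polynomial of $L^\infty$ at $y=v=0$. We have $|F_l|\le Cr$, $|\partial_yF_l|\le CN$ and $|\Sigma|+|\Sigma_y|\le C$. So \eqref{errors} gives
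\begin{equation}\label{squares}
|\cD(F_l^2)|\le Cr^3N,\qquad|\cD(\Sigma^2)|\le Cr^2N.
\end{equation}

Next, $\Im F_l=\omega J_l\rho>0$, and
\[
Z\Im F_l=\Im(ZF_l)-\rho\,\overline{\partial_yF_l}=-\omega J_l\rho\,\big(\overline{v_y}-\dot J_l/J_l+O(r)\big).
\]
Together with \eqref{errors}, this yields
\begin{equation}\label{logs}
\cD\log\Im F_l=\frac{\cD\Im F_l}{\Im F_l}-\frac{|Z\Im F_l|^2}{(\Im F_l)^2}\le-\big|v_y-\dot J_l/J_l\big|^2+CrN.
\end{equation}

\medskip
{\bf Step 4: Conclusion.} Consider
\[
h=\log\Im F_1+\log\Im F_2+r^{-5/2}\Re(F_1^2+F_2^2)+M\Re(\kappa\Sigma^2).
\]
Since $\dot J_1/J_1\ne\dot J_2/J_2$ throughout $[-T,T]$, \eqref{squares} and \eqref{logs} imply
\[
\cD h\le-cN^2+C(r^{1/2}+Mr^2)N<0
\]
when $r$ is small in terms of $M$. So $h$ attains its minimum over $\Omega_j$ at a boundary point $z_j$.

For large $j$, the set $\Omega_j$ contains a point corresponding to $x_j$, at which $F_l\to0$ and $\Sigma\to0$. Hence $h(z_j)\le2\log\delta_j+C$. The last two terms of $h$ are bounded for fixed $r$ and $M$, so $\rho(z_j)\to0$. On the other hand, $\rho\ge\delta_j/2$, so the first two terms add up to at least $2\log\delta_j-C$. Along a subsequence, we obtain a \emph{real} limit point $(t,y,v)$ at which
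\[
r^{-5/2}(F_1^2+F_2^2)+M\Re\big(\kappa\Sigma_\infty(t,y)^2\big)\le C .
\]
Here $\Sigma_\infty$ is continuous, $\Sigma_\infty(t,0)=\sigma(t)$, and $F_1^2+F_2^2\ge c(y^2+v^2)$.

Either $|t|=T$ or $\max(|y|,|v|)=r$. In the first case we get $cM\le C$ for small $r$, which is false for large $M$. In the second case we get $cr^{-1/2}\le C(1+M)$, which is false for small $r$.
\end{proof}

\subsection{Continuation and reflection}
Fix $p_0$ with $E_0=\Hb(p_0)>\min\Hb$. Put $\bn=n(p_0)$, $\bt=\bn^\perp$ and $\tau_0=p_0\cdot\bt$. By (P1), $\Hb$ is strictly increasing in the direction $\bn$ near $p_0$. Thus $p\mapsto(p\cdot\bt,\Hb(p))$ is a homeomorphism near $p_0$, and we denote its inverse by $p(\tau,E)$. Fix an open disc $B_0$ centered at $p_0$, and call an energy $E$ \emph{admissible} if $\Gamma_E\cap B_0\subset\cR$.

\begin{prop}\label{extension}
Assume that $E_0$ is admissible. There is a disc $\Delta\subset\C$ centered at $\tau_0$ with the following property. For every admissible $E$ near $E_0$, the map $\tau\mapsto S_{p(\tau,E)}$ extends to a holomorphic map $S(\cdot,E):\Delta\to C^k$, for every $k$, with bounds independent of $E$. For $\Im\tau>0$, the function $S(\tau,E)$ is the complex solution with $P\cdot\bt=\tau$.
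\end{prop}

\begin{proof}
By Lemma \ref{real} and the intermediate value theorem, there is $\ep_0>0$ such that the following holds for admissible $E$ near $E_0$:
\begin{equation}\label{cover}
|\vartheta-\psi_{p_0}(x)|\le\ep_0\quad\Longrightarrow\quad\vartheta=\psi_{p'}(x)\ \text{ for some }p'\in\Gamma_E\cap B_0 .
\end{equation}
Let $\mathcal N_\eta=\{p(\tau,E'):|\tau-\tau_0|<\eta,\ |E'-E_0|<\eta\}$.

\medskip
{\bf Claim 1:} There is $\eta>0$ such that every complex solution with $|E-E_0|<\eta$, $p\in\mathcal N_\eta$ and $\min b<\eta$ satisfies $|\vartheta-\psi_{p_0}|\le\ep_0$ at each minimum point of $b$.

Otherwise, let $\eta\to0$. By Lemmas \ref{complex}(3) and \ref{real}(1), we obtain a sequence as in Proposition \ref{minprin} with $S_\infty=S_{p_0}$ and $\vartheta_0\ne\psi_{p_0}(x_0)$. The function $\sigma$ is then real and $C^1$, with $\sigma(0)=0$ and
\[
\sigma'(0)=R(x_0)\big(\cos(\vartheta_0-\psi_{p_0}(x_0))-1\big)\ne0 .
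\]
This contradicts Proposition \ref{minprin} with $\kappa=1$ and small $T$.

\medskip
Decrease $\eta$ so that $\mathcal N_\eta\subset B_0$ and \eqref{cover} holds for admissible $E$ with $|E-E_0|<\eta$. From now on, $E$ is admissible and $|E-E_0|<\eta/4$.

\medskip
{\bf Claim 2:} Every point of $\mathcal N_\eta\cap\{\Hb>E\}$ is the real slope of a complex solution at energy $E$.

This region is connected. The real slopes form an open subset of it by Lemma \ref{complex}(4). That subset is nonempty by Lemma \ref{start}, since the strictly convex arc $\Gamma_E\cap\mathcal N_\eta$ meets $\cP$.

To see that the subset is closed, let $S_j$ be complex solutions with real slopes $p_j\to p$ in the region. By Lemma \ref{complex}(3), we only have to exclude $\min b_j\to0$. In that case a subsequence is as in Proposition \ref{minprin}. By Claim 1 and \eqref{cover}, the ray $\gamma$ is a characteristic of some $S_{p'}$ with $p'\in\Gamma_E$. It has no conjugate points, and if $p+i\xi$ is the slope of $S_\infty$, then
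\[
\sigma(t)=(p-p'+i\xi)\cdot\gamma(t)+O(1).
\]
Parts (1) and (3) of Lemma \ref{complex} give $(p-p')\wedge\xi>0$. Hence the number $z_0=(p-p'+i\xi)\cdot n(p')$ is not zero. By Lemma \ref{direction},
\[
\sigma(t)^2/|\gamma(t)|^2\to z_0^2\qquad\text{as }t\to\pm\infty .
\]
This contradicts Proposition \ref{minprin} with $\kappa=z_0^{-2}$ and large $T$.

\medskip
We now change the parameter from $p$ to $\tau=P\cdot\bt$. Fix a real $\tau_1$ with $|\tau_1-\tau_0|<\eta/2$. Consider the complex solutions with $p=p(\tau_1,E')$, where $E<E'\le E_0+\eta/2$. They have $\Re\tau=\tau_1$. For $p'=p(\tau_1,E)$, the vector $p-p'$ is a bounded positive multiple of $\bn$, so Lemma \ref{complex}(1) gives
\[
c\,\Phi(m(S))\le\Im\tau=\bn\wedge\xi\le Cm(S).
\]
By Lemma \ref{complex}, $\Im\tau$ is continuous in $E'$, and it tends to $0$ exactly when $E'-E\to0$, uniformly in $\tau_1$ and $E$.

Thus the values of $\tau$ cover the upper half of a disc centered at $\tau_0$, whose radius does not depend on $E$. On this half-disc, $S$ is a bounded holomorphic function of $\tau$ with values in $C^0$, by parts (2)--(4) of Lemma \ref{complex}. By Lemmas \ref{complex}(3) and \ref{real}(1), it tends to the real function $S_{p(\tau_1,E)}$ as $\tau\to\tau_1$. The Schwarz reflection principle extends it to the full disc.

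Finally, consider the Fourier coefficients of $S-P\cdot x$. They are holomorphic and uniformly bounded on the disc. By Lemma \ref{complex}(4), on a small disc in the upper half they decay faster than any power of the frequency, uniformly for $E$ near $E_0$. The two-constants theorem gives the same rapid decay on any smaller concentric disc $\Delta$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main1}}]
Let $p_0\in I$. By Lemma \ref{real}, the normalized solution of \eqref{cell} is unique, and $E$ is admissible if $B_0$ is small. Proposition \ref{extension} shows that $S(\tau,E)$ and its slope $p(\tau,E)$ are real analytic in $\tau$. This proves the assertions on analyticity and smoothness.

For fixed $x$, the angle $\psi(x,\tau)$ is holomorphic near $\tau_0$. It is real for real $\tau$ and has positive imaginary part for $\Im\tau>0$. Hence $\psi_\tau>0$ on the real axis. With Lemma \ref{real}(3), this shows that $(x,p)\mapsto(x,\psi_p(x))$ is a diffeomorphism from $\T\times I$ onto an open subset of the energy level. Finally, \eqref{null} gives
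\begin{equation}\label{curv}
p_\tau\wedge p_{\tau\tau}=\av{X_\tau\wedge X_{\tau\tau}}=\av{R^2\psi_\tau^3}>0,
\end{equation}
so the curvature of $I$ is positive.
\end{proof}

\section{Proofs of Theorems \ref{main2}, \ref{main3} and \ref{main4}}

We first show that strict convexity on one side of a level curve propagates across it. The argument is the classical one behind Bernstein's theorem on separately analytic functions; see \cite{JP}.

\begin{lem}\label{cross}
In the setting of Proposition \ref{extension}, assume that all energies in a nondegenerate closed interval $J$ with endpoint $E_0$ are admissible. Then $p_0\in\cO$, and $\Hb$ and $p\mapsto S_p\in C^k$ are real analytic near $p_0$.
\end{lem}

\begin{proof}
Fix $k\ge1$. Map $\Delta$ conformally onto the unit disc with coordinate $w$, so that $w=0$ corresponds to a point with $\Im\tau>0$. For $E\in J$ near $E_0$, expand
\[
S(\tau,E)=\sum_{l\ge0}c_l(E)w^l,\qquad \|c_l(E)\|_{C^k}\le C .
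\]
By parts (2) and (4) of Lemma \ref{complex}, $S$ extends holomorphically in both variables near $(w,E)=(0,E_0)$. So the $c_l$ extend holomorphically to a fixed disc $\{|E-E_0|<\ep\}$, where $\|c_l\|_{C^k}\le CK^l$ for some $K>1$. The two-constants theorem gives
\[
\|c_l(E)\|_{C^k}\le CK^{l\chi(E)},
\]
where $\chi$ is the harmonic measure of the circle in this disc slit along $J$. Since $\chi(E)\to0$ as $E\to E_0$, the series converges in a full neighborhood of $(\tau_0,E_0)$ in $\C^2$.

By the identity theorem, its sum solves \eqref{eik}, has $P\cdot\bt=\tau$, and is real for real $(\tau,E)$. Its slope is therefore $p(\tau,E)$, on both sides of $E_0$. By \eqref{curv} and continuity, all level curves have positive curvature near $p_0$. Hence $p_0\in\cO$.

Since $\Hb$ is locally Lipschitz and $\Hb(p(\tau,E))=E$, the vector $p_E$ is a nonzero multiple of $\bn$. Also $p_\tau\cdot\bt=1$. The analytic inverse function theorem finishes the proof.
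\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main2}}]
Lemma \ref{real}(2) gives $\cO\subset\cR$, so analyticity follows from Lemma \ref{cross}.

On the universal cover of $\{\Hb>\min\Hb\}$, use the coordinates $(s,E)$, where $s$ is the polar angle around a minimum point and $E=\Hb$. Let $\tilde\cO$ be the preimage of $\cO$. We prove the stronger statement that
\begin{equation}\label{interval}
\text{each component of $\tilde\cO$ meets each line $\R\times\{E\}$ in an interval.}
\end{equation}

Let $s_1<s_2$, and let $J$ be an open interval with $\{s_1,s_2\}\times J\subset\tilde\cO$. The set
\[
J'=\{E\in J:[s_1,s_2]\times\{E\}\subset\tilde\cO\}
\]
is open. Suppose that $E_0\in J$ is an endpoint of one of its components. Since $\cR$ is closed in $\{\Hb>\min\Hb\}$, Lemma \ref{cross} applies at every point of $(s_1,s_2)\times\{E_0\}$. So $E_0\in J'$, a contradiction. Hence $J'$ is either empty or equal to $J$.

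Call a component of $\tilde\cO\cap(\R\times\{E\})$ a leaf, and give the set of leaves the quotient topology. The function $E$ is a local homeomorphism from this space to $\R$. By the previous paragraph, two distinct leaves on the same level have disjoint neighborhoods, so the space is Hausdorff. Any two distinct points in one component are then joined by an injective path. Along that path $E$ is locally injective, hence strictly monotone. So $E$ is injective on each component, which is \eqref{interval}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main3}}]
A lift of the closed curve joins $(s,E)$ to $(s+2\pi l,E)$ with $l\ne0$. By \eqref{interval}, $\Gamma_E\subset\cO$. The same then holds for all nearby energies.

We are now in the situation of the theorems of Hopf and Bialy, and we include the short integral argument. By Lemma \ref{real}(3) and the inequality $\psi_\tau>0$, as $p$ runs counterclockwise around $\Gamma_E$, the vector $DS_p(x)$ runs once counterclockwise around a circle of radius $R(x)$. So \eqref{null} gives
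\[
|\{\Hb\le E\}|=\frac12\oint p\wedge dp=\pi\av{R^2}.
\]
On the other hand, $p+\av U=\av{Re(\psi_p)}$, so $\{\Hb\le E\}$ lies in a disc of radius $\av R$. Hence $R$ is constant and $\Gamma_E$ is the boundary of that disc. Equality in $|\av{e(\psi_p)}|\le1$ shows that $\psi_p$ is constant, and therefore $\curl U=0$.

Since $R^2=(E-W)/a$ is constant for two values of $E$, both $a$ and $W$ are constant. In the flame model, $V$ is curl free, divergence free and of mean zero, so it vanishes.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main4}}]
Parametrize the elliptic arc counterclockwise by $p(s)$ with $p''=-p$. Then
\[
p\wedge p'=p'\wedge p''=p''\wedge p'''=c_0
\]
for a constant $c_0$. By Theorem \ref{main1}, the field $X=DS_{p(s)}=Re(\psi)$ is smooth in $(x,s)$, and $q=\partial_s\psi>0$. In the frame $e=e(\psi)$, $e^\perp$ we have
\[
X'=Rq\,e^\perp,\quad X''=R(q'e^\perp-q^2e),\quad X'''=R\big((q''-q^3)e^\perp-3qq'e\big).
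\]
All four fields $X,\dots,X'''$ are gradients, so \eqref{null} yields
\[
\av{R^2q}=\av{R^2q^3}=\av{R^2(q^5+3qq'^2-q^2q'')}=c_0 .
\]
Differentiating $\av{R^2q^3}=c_0$ twice gives $\av{R^2(q^2q''+2qq'^2)}=0$. Therefore $\av{R^2(q^5+5qq'^2)}=c_0$, and
\[
\big\langle R^2q\,\big((q^2-1)^2+5q'^2\big)\big\rangle=c_0-2c_0+c_0=0 .
\]
Thus $q\equiv1$. Both $X$ and $X'=X^\perp$ are then curl free and periodic, so $X$ is constant in $x$. Hence $R$ is constant, and the metric $R^2|dx|^2$ is flat.
\end{proof}

Finally, we return to the burning velocity.

\begin{proof}[{\bf Proof of Corollary \ref{flame}}]
Here $\Hb(0)=0$ and $\Hb(p)\ge|p|^2$. We use \cite[Lemma 2.1]{JTY}, which holds for every $r>0$ by scaling. It states that, for a unit vector $p$, the infimum in \eqref{alpha} is attained at a unique $\lambda(p,r)$. It also states that $\lambda(p,r)p$ lies on a flat piece of $\Hb$ if and only if $p/\alpha(p,r)$ lies on a segment of $\{\alpha(\cdot,r)=1\}$. By uniqueness $\lambda$ is continuous, and it is nondecreasing in $r$.

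Suppose that (1) and (2) both fail. Then $\lambda(p,r_1)<\lambda(p,r_2)$ for every $p$, since otherwise $\alpha(p,\cdot)$ would be affine on $[r_1,r_2]$. The open annulus
\[
\{\lambda p:\ |p|=1,\ \lambda(p,r_1)<\lambda<\lambda(p,r_2)\}
\]
surrounds the origin and meets no flat piece. Theorem \ref{main3} gives $V\equiv0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AABZ}
M. Arcostanzo, M.-C. Arnaud, P. Bolle, M. Zavidovique, \emph{Tonelli Hamiltonians without conjugate points and $C^0$ integrability}, Math. Z. 280 (2015), 165--194.

\bibitem{Ar}
M.-C. Arnaud, \emph{Fibr\'es de Green et r\'egularit\'e des graphes $C^0$-lagrangiens invariants par un flot de Tonelli}, Ann. Henri Poincar\'e 9 (2008), 881--926.

\bibitem{AIM}
K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

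\bibitem{Ba}
V. Bangert, \emph{Geodesic rays, Busemann functions and monotone twist maps}, Calc. Var. Partial Differential Equations 2 (1994), 49--63.

\bibitem{Bat}
S. M. Bates, \emph{Toward a precise smoothness hypothesis in Sard's theorem}, Proc. Amer. Math. Soc. 117 (1993), 279--283.

\bibitem{Be}
P. Bernard, \emph{Existence of $C^{1,1}$ critical sub-solutions of the Hamilton--Jacobi equation on compact manifolds}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 445--452.

\bibitem{Bi}
M. L. Bialy, \emph{Rigidity for periodic magnetic fields}, Ergodic Theory Dynam. Systems 20 (2000), 1619--1626.

\bibitem{BP}
J. Bohr, G. P. Paternain, \emph{The transport Oka--Grauert principle for simple surfaces}, J. \'Ec. polytech. Math. 10 (2023), 727--769.

\bibitem{CMSS}
C. Carminati, S. Marmi, D. Sauzin, A. Sorrentino, \emph{On the regularity of Mather's $\beta$-function for standard-like twist maps}, arXiv:2003.01402.

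\bibitem{Ca}
M. J. Carneiro, \emph{On minimizing measures of the action of autonomous Lagrangians}, Nonlinearity 8 (1995), 1077--1085.

\bibitem{EG}
L. C. Evans, D. Gomes, \emph{Effective Hamiltonians and averaging for Hamiltonian dynamics. I}, Arch. Ration. Mech. Anal. 157 (2001), 1--33.

\bibitem{Fa}
A. Fathi, \emph{Regularity of $C^1$ solutions of the Hamilton--Jacobi equation}, Ann. Fac. Sci. Toulouse Math. 12 (2003), 479--516.

\bibitem{Ho}
E. Hopf, \emph{Closed surfaces without conjugate points}, Proc. Nat. Acad. Sci. U.S.A. 34 (1948), 47--51.

\bibitem{JP}
M. Jarnicki, P. Pflug, \emph{Separately Analytic Functions}, European Mathematical Society, 2011.

\bibitem{JTY}
W. Jing, H. V. Tran, Y. Yu, \emph{Inverse problems, non-roundness and flat pieces of the effective burning velocity from an inviscid quadratic Hamilton--Jacobi model}, Nonlinearity 30 (2017). Numbering refers to the arXiv version.

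\bibitem{LM}
C. LeBrun, L. J. Mason, \emph{Zoll manifolds and complex surfaces}, J. Differential Geom. 61 (2002), 453--535.

\bibitem{LPV}
P.-L. Lions, G. C. Papanicolaou, S. R. S. Varadhan, \emph{Homogenization of Hamilton--Jacobi equations}, unpublished preprint, 1987.

\bibitem{MT}
R. Magnanini, G. Talenti, \emph{On complex-valued solutions to a 2D eikonal equation. I. Qualitative properties}, Contemp. Math. 238 (1999), 203--229.

\bibitem{MS94}
A. Majda, P. E. Souganidis, \emph{Large scale front dynamics for turbulent reaction--diffusion equations with separated velocity scales}, Nonlinearity 7 (1994), 1--30.

\bibitem{MaSo}
D. Massart, A. Sorrentino, \emph{Differentiability of Mather's average action and integrability on closed surfaces}, Nonlinearity 24 (2011), 1777--1793.

\bibitem{Mo}
S. Motonaga, \emph{Properties of action-minimizing sets and weak KAM solutions via Mather's averaging functions}, arXiv:2210.17307.

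\bibitem{Yu}
Y. Yu, \emph{Geometry of the minimal level set of the effective Hamiltonian in two dimensions}, arXiv:2602.23470.

\end{thebibliography}

\end{document}
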